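\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\comps}{{\mathbb C}}
\newcommand{\reals}{{\mathbb R}}
\newcommand{\nats}{{\mathbb N}}
\newcommand{\disc}{{\mathbb D}}
\newcommand{\pt}{\mathbin{\hat\otimes}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\ball}{\operatorname{ball}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\begin{document}
\title{Biprojective, amenable, radical Banach algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
Every radical Banach algebra embeds isometrically into a radical Banach algebra
with amenability constant one. If the given algebra is commutative and separable,
the larger one can be chosen singly generated and biprojective. We also construct
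a commutative, amenable, radical Banach algebra without zero divisors, and another
with compact multiplication. The method yields, in addition, an
infinite-dimensional, reflexive, contractible Banach algebra.
\end{abstract}

For a complex Banach algebra $A$, the projective tensor product $A\pt A$ is a
Banach $A$-bimodule via $a.(b\otimes c).d:=ab\otimes cd$. We denote the product
map by $\pi\colon A\pt A\to A$ and put
\[
  [a,M]:=a.M-M.a \qquad (a\in A,\ M\in A\pt A).
\]

\begin{definition}
A Banach algebra $A$ is called
\begin{enumerate}
\item[(i)] \emph{amenable} if there is a bounded net $(M_\alpha)$ in $A\pt A$
with $[a,M_\alpha]\to0$ and $\pi(M_\alpha)a\to a$ for all $a\in A$, and
\emph{$1$-amenable} if we can have $\|M_\alpha\|\le1$;
\item[(ii)] \emph{biprojective} if some bounded bimodule map
$\rho\colon A\to A\pt A$ is a right inverse of $\pi$;
\item[(iii)] \emph{contractible} if it is unital and has a \emph{diagonal},
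i.e.\ some $M\in A\pt A$ with $\pi(M)=1$ and $[a,M]=0$ for all $a\in A$.
\end{enumerate}
\end{definition}

By a theorem of B.\ E.\ Johnson (\cite{Joh}), (i) is equivalent to the usual
definition through derivations. No bound below $1$ is possible unless $A=\{0\}$.
Contractible is the same as unital and biprojective; see \cite{Hel}. A non-zero
radical algebra has no identity, so for such algebras the natural substitute for
contractibility is to be both amenable and biprojective.

P.\ C.\ Curtis asked whether a radical Banach algebra can be amenable at all.
V.\ Runde (\cite{Run1}) found an example among the quotients of the group algebra
of a solvable Lie group. The commutative case, left open there, was settled by
C.\ J.\ Read (\cite{Rea}):

\begin{theorem}
There is a non-zero, commutative, amenable, radical Banach algebra.
\end{theorem}

This leads one to ask how large the class of such algebras is:

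\begin{question}\label{q1}
Which radical Banach algebras are closed subalgebras of amenable, radical ones?
\end{question}

A Banach algebra has \emph{compact multiplication} if left and right
multiplication by each of its elements are compact operators. R.\ J.\ Loy,
C.\ J.\ Read, V.\ Runde, and G.\ A.\ Willis (\cite{LRRW}) proved that an amenable
algebra of this kind is biprojective, and they determined the semisimple ones with
the approximation property. On the radical side, they constructed an integral
domain with compact multiplication which is \emph{weakly} amenable. I know of no
earlier answer to any part of the next question.

\begin{question}\label{q2}
Can a non-zero, amenable, radical Banach algebra be biprojective? Can it have
compact multiplication, be singly generated, or be an integral domain?
\end{question}

The unital counterparts are long-standing problems:

\begin{question}\label{q3}
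Is there an infinite-dimensional, contractible Banach algebra? Is there an
infinite-dimensional, amenable Banach algebra which is reflexive?
\end{question}

For the first, see \cite{Oza}; an example cannot have the approximation property.
The second goes back to \cite{GRW}; partial results are in \cite{Run2}, and an
example cannot be a Hilbert space.

We shall answer the three questions as follows.
\begin{itemize}
\item Every radical Banach algebra embeds isometrically into a $1$-amenable,
radical one, and commutativity can be preserved (Theorem \ref{general} and
Corollary \ref{comm}).
\item Every separable, commutative, radical Banach algebra embeds isometrically
into one which is singly generated, $1$-amenable, biprojective, and radical. This
is our main result (Theorem \ref{main}).
\item A non-zero, commutative, amenable, radical Banach algebra can be an integral
domain (Theorem \ref{domain}), and it can have compact multiplication
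(Theorem \ref{compact}).
\item Both parts of Question \ref{q3} have a positive answer
(Theorem \ref{contr} and Corollary \ref{refl}).
\end{itemize}

Two ideas are borrowed. Adjoining approximate diagonals one at a time is Read's
strategy. Telescoping normalized traces with the help of random signs is the
device of P.\ Enflo and A.\ M.\ Davie for the approximation problem
(\cite{Enf}, \cite{Dav}). The results of these papers are not used.

We write $\ball A$ for the closed unit ball of $A$, and $A^\#$ for $A\oplus_1\comps$.
Unital algebras which are given in advance have $\|1\|=1$. An \emph{extension} of
$A$ is a Banach algebra containing $A$ isometrically as a subalgebra.

Upper norm estimates for elements and tensors survive in every extension. Hence,
if each of a family of tasks can be solved in some extension, all can be solved
together. We well-order the tasks posed in $A$, solve them in turn, take completed
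unions at limit ordinals, and repeat the whole process countably many times. We
call this an \emph{exhaustion}. For separable algebras we take the data of the
tasks from a countable dense subset of each stage, and the exhaustion can then be
arranged as a sequence $A_0\subset A_1\subset\cdots$ with one task per step.

\medskip
We begin with a supply of almost orthogonal vectors. Throughout, $q:=1/64$. For
$n\ge1$ and $0\le k\le n$, we put $n':=n+1$ if $k=0$, and $n':=n$ otherwise.

\begin{lemma}\label{vectors}
There are a partition of $\nats$ into finite sets $J_n$ with $|J_n|^{-1/2}\le q^n$,
disjoint, finite, non-empty index sets $I(n,k)$, and real vectors
$\xi_\nu,\eta_\nu\in\ell^2$ for $\nu\in I(n,k)$, such that:
\begin{enumerate}
\item[(i)] $\xi_\nu$ has entries $\pm|J_n|^{-1/2}$ on $J_n$, $\eta_\nu$ has entries
$\pm|J_{n'}|^{-1/2}$ on $J_{n'}$, and all their other entries vanish;
\item[(ii)] the inner product of $\xi_\nu$, or of $\eta_\nu$, with any other member
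of the whole list has modulus at most $q^n$;
\item[(iii)] with $P_n:=|J_n|^{-1}\sum_{j\in J_n}\delta_j\otimes\delta_j$, the
averages over $\nu\in I(n,k)$ of $\xi_\nu\otimes\xi_\nu$,
$\eta_\nu\otimes\eta_\nu$, and $\xi_\nu\otimes\eta_\nu$ are within $q^n$ of $P_n$,
$P_{n'}$, and $0$, respectively, in $\ell^1(\nats^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|J_n|=m_n:=N^n$ with an integer $N\ge q^{-4}$, let $|I(n,k)|=m_{n+1}^4$, and
choose all signs independently and uniformly. At most $2(n+1)m_n^8$ vectors live on
$J_n$. By Hoeffding's inequality, two of them have inner product of modulus greater
than $m_n^{-1/4}$ with probability at most $2\exp(-m_n^{1/2}/2)$.

Each average in (iii) has the stated expectation. It is an $m\times m'$ matrix with
$m,m'\le m_{n+1}$ whose entries have standard deviation at most
$(mm'|I(n,k)|)^{-1/2}$. Its expected $\ell^1$-error is therefore at most
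$1/m_{n+1}$, and the error exceeds $m_n^{-1/4}$ with probability at most
$m_n^{-3/4}$. For large $N$, all these probabilities add up to less than $1$.
Since $m_n^{-1/4}\le q^n$, the claim follows.
\end{proof}

Fix such a system. If $\nu\in I(n,k)$, we say that $\nu$, and every object indexed
by $\nu$, has \emph{level} $n$.

Suppose that elements $s_j,t_j$ $(j\in\nats)$ and $x_0=1,x_1,x_2,\dots$ of some
algebra are given. Let $s(\xi):=\sum_j\xi(j)s_j$ and $t(\xi):=\sum_j\xi(j)t_j$, and
for $\nu\in I(n,k)$ define
\[
  Z_n:=\frac1{|J_n|}\sum_{j\in J_n}t_j\otimes s_j,\qquad
  w_\nu:=x_kt(\xi_\nu)+t(\eta_\nu),\qquad
  v_\nu:=s(\xi_\nu)-s(\eta_\nu)x_k .
\]
Expanding $w_\nu\otimes v_\nu$ and using (iii), we obtain
\begin{equation}\label{key}
  x_k.Z_n-Z_{n'}.x_k=\frac1{|I(n,k)|}\sum_{\nu\in I(n,k)}w_\nu\otimes v_\nu+R_{n,k}.
\end{equation}
Here $R_{n,k}$ is a linear combination of tensors $yt_j\otimes s_ly'$ with
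$y,y'\in\{1,x_k\}$ and $j,l\in J_n\cup J_{n'}$, and the moduli of its coefficients
add up to at most $4q^n$. The left side of \eqref{key} is $Z_n-Z_{n+1}$ if $k=0$,
and $[x_k,Z_n]$ otherwise.

Write $w_\nu=\sum_jw_{\nu j}t_j$ and $v_\nu=\sum_js_jv_{\nu j}$, where
$w_{\nu j}:=\xi_\nu(j)x_k+\eta_\nu(j)$ and $v_{\nu j}:=\xi_\nu(j)-\eta_\nu(j)x_k$.
In any algebra norm with $\|x_k\|\le1$ for all $k\ge0$, we have, for $\nu$ of level
$n$ and $\nu'$ of level $m$,
\begin{equation}\label{pair}
  \|w_{\nu j}\|,\ \|v_{\nu j}\|\le2q^n
  \qquad\text{and}\qquad
  \Big\|\sum_jw_{\nu j}v_{\nu'j}\Big\|\le4q^{\max(n,m)}.
\end{equation}
For $\nu\ne\nu'$, the last sum involves four inner products, all small by (ii).
For $\nu=\nu'$, the two large terms are $x_k$ and $-x_k$, and they cancel.
Because of \eqref{pair}, we shall be able to declare $w_\nu$ and $v_\nu$ small
without making the norm collapse. Then \eqref{key} produces diagonals.

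\medskip
Our first application needs a way to keep an exhaustion radical. Call an extension
$B$ of $A$ \emph{hereditary} if $aBa'\subset\overline{aA^\#a'}$ for all $a,a'\in A$.
This property is transitive and passes to completed unions of chains.

\begin{lemma}\label{hered}
If $B$ is a hereditary extension of a radical Banach algebra $A$, then
$A\subset\rad B$.
\end{lemma}

\begin{proof}
Let $a_1,a_2\in A$ and $b\in B^\#$. Then $a_2ba_1\in A$ is quasinilpotent, and hence
so is $a_1a_2b$. Thus $a_1a_2\in\rad B$. For $a\in A$, it follows that
$aba\in\overline{aA^\#a}\subset\rad B$. So $(ab)^2$, and with it $ab$, is
quasinilpotent for every $b\in B^\#$. Hence $a\in\rad B$.
\end{proof}

\begin{theorem}\label{general}
Every Banach algebra $A$ has a $1$-amenable, hereditary extension, which is radical
if $A$ is.
\end{theorem}

\begin{proof}
Let $x_1,\dots,x_r\in\ball A$ and $\delta>0$. We find a hereditary extension $B$,
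radical if $A$ is, and $M\in\ball(B\pt B)$ with $\|[x_k,M]\|\le5\delta$ and
$\|\pi(M)x_k-x_k\|\le2\delta$. An exhaustion then finishes the proof. Indeed, the
radical is closed, so Lemma \ref{hered} shows that radicality survives at limit
stages.

First we adjoin an approximate unit. Give the matrix algebra ${\mathbb M}_m$ its
operator norm, where $m\ge\delta^{-2}$. Let $S$ be the nilpotent shift and $P$ the
orthogonal projection onto the constant vectors. Embed $A$, via $a\mapsto a\otimes P$,
into
\[
  A\otimes{\mathbb M}_m+1\otimes\operatorname{span}\{S,\dots,S^{m-1}\}
  \subset A^\#\pt{\mathbb M}_m .
\]
This extension is hereditary, and it is radical if $A$ is. The element
$e:=1\otimes S$ satisfies $\|e\|\le1$ and $\|ex_k-x_k\|,\|x_ke-x_k\|\le\delta$. We may
thus suppose that $A$ contains such an $e$.

Let $n\ge r$, and let $\mathcal M$ be the algebra of matrices over $A^\#$ indexed by
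$\{0\}\cup J_n$, with matrix units $E_{jl}$. Put $t_j:=E_{0j}$ and $s_j:=E_{j0}$, and
identify $a\in A^\#$ with $aE_{00}$. With $j\in J_n$, $\nu\in I(n,k)$, and
$1\le k\le r$, let
\[
  \mathcal W:=\{E_{00},\,t_j,\,4^nw_\nu\}\qquad\text{and}\qquad
  \mathcal V:=\{E_{00},\,s_j,\,4^nv_\nu\}.
\]
By \eqref{pair}, $wv\in\ball A^\#$ for all $w\in\mathcal W$ and $v\in\mathcal V$. Norm
the space of columns $\mathcal ME_{00}$ by $\|\zeta\|:=\max_{w\in\mathcal W}\|w\zeta\|$,
and give $\mathcal M$ the resulting operator norm. It is equivalent to the entrywise
norm, and $\|vaw\|\le\|a\|$ for $v\in\mathcal V$, $a\in A^\#$, and $w\in\mathcal W$.
Hence $\mathcal V\cup\mathcal W\subset\ball\mathcal M$. Testing on $\zeta=E_{00}$, we
also see that $A$ is embedded isometrically.

Let $B$ be the ideal of matrices with entries in $A$. It is a hereditary extension
of $A$, radical if $A$ is. Put $M:=e.Z_n.e\in\ball(B\pt B)$. Then $\pi(M)=e^2$, and
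\eqref{key} gives
\[
  \|[x_k,M]\|\le2\|x_ke-ex_k\|+\|e.[x_k,Z_n].e\|\le4\delta+16^{-n}+4q^n .
\]
It remains to take $n$ large.
\end{proof}

\medskip
For commutative algebras we use power series in place of matrices. Conditions (i)
to (iii) in the next definition will be needed only to rule out zero divisors.

\begin{definition}\label{ext}
Let $A$ be a commutative, unital Banach algebra, and let $B$ be a commutative
extension with the same identity. We call $B$ an \emph{$\varepsilon$-extension} if
there are a contractive, $A$-linear map $E\colon B\to A$ with $E1=1$, a probability
space $\Omega$, and a multiplicatively closed set $\Gamma\ni(1,1)$ of pairs $(y,f)$,
with $y\in B$ and $f\colon\Omega\to\overline\disc$ measurable, such that:
\begin{enumerate}
\item[(i)] $\|Ey-(\int f)1\|\le\varepsilon$ for all $(y,f)\in\Gamma$;
\item[(ii)] for each $(y,f)\in\Gamma$, there is $y'$ with $(y',\bar f)\in\Gamma$;
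\item[(iii)] $\ball B$ is the closed convex hull of
$\{ay: a\in\ball A,\ (y,f)\in\Gamma\}$.
\end{enumerate}
\end{definition}

An $\varepsilon'$-extension of an $\varepsilon$-extension is an
$(\varepsilon+\varepsilon')$-extension. To see this, compose the two maps, and use
the pairs $(yy',f\otimes f')$ on $\Omega\times\Omega'$.

Let $A\{z\}$ be the Banach algebra of formal power series over $A$ with
$\|\sum a_nz^n\|_0:=\sum\|a_n\|/n!<\infty$. The element $z$ is quasinilpotent, and
the algebra $H^\infty(\disc,A)$ of bounded, holomorphic, $A$-valued functions on the
unit disc embeds continuously into $A\{z\}$.

\begin{lemma}\label{renorm}
Let $0<\varepsilon<1/2$, let $c_0=1,c_1,c_2,\ldots\in A$ satisfy
$\sum\|c_n\|<\infty$, and define $\Phi(\sum a_nz^n):=\sum a_nc_n$ on
$H^\infty(\disc,A)$. Let $\Sigma\ni(1,1)$ be a multiplicatively closed set of pairs
$(F,f)$, with $F$ in a bounded subset of $H^\infty(\disc,A)$ and
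$f\colon\Omega\to\overline\disc$ measurable. Suppose that $\Sigma$ satisfies
\emph{(i)} and \emph{(ii)} of Definition \ref{ext} with $\Phi$ in place of $E$.

Then $A\{z\}$ has an equivalent norm making it a $2\varepsilon$-extension of $A$, with
$\|F\|\le1+2\varepsilon$ for $(F,f)\in\Sigma$, and with
$E(\sum a_nz^n)=\sum_{n<N}a_nc_n$ for some $N$.
\end{lemma}

\begin{proof}
By Cauchy's estimates, we can choose $N$ such that $\|EF-\Phi F\|\le\varepsilon$ for
all $(F,f)\in\Sigma$. Choose $\kappa\in(0,1]$ such that $\|E(gF)\|\le\varepsilon$
whenever $\|g\|_0\le\kappa$ and $(F,f)\in\Sigma$. Let $\Gamma$ consist of $(1,1)$ and
the pairs
\[
  (tF,tf)\quad\text{and}\quad(gF,0)\qquad
  \big((F,f)\in\Sigma,\ 0\le t\le(1+2\varepsilon)^{-1},\ \|g\|_0\le\kappa\big).
\]
Then $\Gamma$ is multiplicatively closed and satisfies (ii), as well as (i) with
$2\varepsilon$. Moreover, $\|Ey\|\le1$ for all $(y,f)\in\Gamma$. The closed convex
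hull in (iii) is a bounded, balanced, multiplicatively closed neighborhood of $0$.
It is thus the unit ball of an equivalent algebra norm. It contains $\ball A$, and
$E$ maps it into $\ball A$. So $E$ is contractive, and $A$ is embedded isometrically.
\end{proof}

The decay of oscillatory integrals drives part (a) of the next lemma, as it does the
classical counterexamples to spectral synthesis (\cite{Mal}). Part (c) is an
approximate form of the adjunction of roots from \cite{AH}.

\begin{lemma}\label{tasks}
Let $A$ be a commutative, unital Banach algebra, and let $\varepsilon,\delta>0$. Each
of the following tasks can be solved in an $\varepsilon$-extension $B=A\{z\}$ of the
form described in Lemma \ref{renorm}.
\begin{enumerate}
\item[(a)] Given $x\in\rad A$, find $M\in B\pt B$ with $\pi(M)=1$,
$\|M\|\le1+\delta$, and $\|[x,M]\|\le\delta$.
\item[(b)] Given a finite set $X\subset\rad A$, find $e\in\comps z$ with
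$\|e\|\le1$ and $\|ex-x\|\le2\delta$ for $x\in X$.
\item[(c)] Given $a,b\in\rad A$, find $a'\in\comps z$, $\lambda\in\comps$, and
$d\ge1$ with $\|a'-a\|\le2\delta$ and $\|\lambda a'^d-b\|\le2\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may decrease $\varepsilon$ and $\delta$, so it is enough to produce
$2\varepsilon$-extensions for small $\varepsilon$ and $\delta\le1$. Put
$\beta:=1+2\varepsilon\le2$.

(a) Choose $K>4$ and $\varepsilon$ such that $\beta^2K/(K-4)\le(1+\delta)^{1/2}$, and
let $\gamma:=\delta/(78K)$. Since $x$ is quasinilpotent,
\[
  C:=\sup_{t\in\reals}e^{-\gamma|t|}\|e^{itx}\|<\infty .
\]
For $L\ge1$, to be fixed shortly, let $\kappa:=\gamma/L$. Let $\theta$ map $\disc$
conformally onto the rectangle
$\{|\operatorname{Re}|<2,\ |\operatorname{Im}|<\kappa/4\}$, and put
\[
  H_1:=\theta,\qquad H_2:=\theta^2+x/L,\qquad
  \Phi F:=\int_0^1F(\theta^{-1}(\omega))\,d\omega .
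\]
The corresponding $c_n$ decay geometrically. With $\Omega=[0,1]$, let $\Sigma$ consist
of the pairs
\[
  F=c\,(\theta/3)^je^{isH_1+itH_2},\qquad
  f(\omega)=c\,(\omega/3)^je^{is\omega+it\omega^2},
\]
where $j\ge0$, $s,t\in\reals$, and $0\le c\le e^{-\kappa|s|-2\kappa|t|}$. This set is
multiplicatively closed and satisfies (ii). Since $|\theta|\le3$ and
$|\operatorname{Im}\theta|,|\operatorname{Im}\theta^2|\le\kappa$, we have
$\|F\|_\infty\le C$. Furthermore, $\Phi F=(\int f)e^{itx/L}$.

Van der Corput's lemma (\cite[VIII.1.2]{Ste}) provides an absolute constant $C_0$ with
\[
  \Big|\int_0^1e^{is\omega+it\omega^2}\psi(\omega)\,d\omega\Big|
  \le C_0|t|^{-1/2}\Big(|\psi(1)|+\int_0^1|\psi'|\Big)
\]
for smooth $\psi$. Hence $|\int f|\le c\min(1,C_0|t|^{-1/2})$, and therefore
\[
  \Big\|\Phi F-\int f\Big\|\le
  \min\big(e^{|t|\|x\|/L}-1,\ (C+1)C_0|t|^{-1/2}\big).
\]
As $C$ does not depend on $L$, the right side is at most $\varepsilon$ for all $t$ once
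$L$ is large. So Lemma \ref{renorm} applies.

In $B$, we now have $\|H_1\|\le6$ and $\|e^{isH_k}\|\le\beta e^{2\kappa|s|}$. Let
$\alpha:=K\kappa$ and
\[
  M_k:=\alpha\int_0^\infty e^{-\alpha s}\,e^{isH_k}\otimes e^{-isH_k}\,ds
  \qquad(k=1,2).
\]
Then $\pi(M_k)=1$ and $\|M_k\|\le(1+\delta)^{1/2}$. Integration by parts gives
$i[H_k,M_k]=\alpha(M_k-1\otimes1)$. The product $M:=M_1M_2$ in the commutative algebra
$B\pt B$ thus satisfies $\|[H_k,M]\|\le6\alpha$. Since $x=L(H_2-H_1^2)$, we conclude that
\[
  \|[x,M]\|\le L(6\alpha+72\alpha)=\delta .
\]

(b) Let $\Omega$ be a point, and let $\Phi$ be evaluation at $1-\gamma$. Let $\Sigma$
be generated by $(1,1)$, $(z,1-\gamma)$, and the pairs $((1-z)x/\delta,0)$ with
$x\in X$. It is bounded because each $2x/\delta$ is quasinilpotent. Condition (i)
holds as soon as $\gamma\|x\|/\delta\le\varepsilon$ for all $x\in X$. For $e:=z/\beta$,
we get $\|e\|\le1$ and $\|ex-x\|\le\delta+2\varepsilon\|x\|$, which suffices for small
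$\varepsilon$.

(c) Let $r:=\delta/4$, and let $c_{dl+j}:=(b/r)^l(a/r)^j$ for $l\ge0$ and $0\le j<d$.
Then $\sum\|c_n\|$ is bounded independently of $d$. Let $\Omega$ be a point, and let
$\Sigma$ be generated by $(1,1)$, $(F_1,0)$, and $(F_2,0)$, where
$F_1:=(rz-a)/\delta$ and $F_2:=(rz^d-b)/\delta$. Since $\|a^j\|,\|b^j\|\le Cr^j$ for
some $C$, we have $\|F_k^j\|_\infty\le C2^{-j}$. Now $\Phi$ annihilates all multiples
of $F_2$, and also $F_1^j$ for $1\le j<d$. So (i) holds if $d$ is large. Take
$a':=rz$ and $\lambda:=r^{1-d}$.
\end{proof}

\begin{proposition}\label{tower}
Let $\mathcal A$ be the result of an exhaustion by commutative, unital extensions, and
let $I$ be the closure of the union of the radicals of its stages. Then $I$ is a
radical ideal of $\mathcal A$. If the tasks \emph{(a)} and \emph{(b)} have been solved,
$I$ is $1$-amenable. If $I$ is separable and the tasks \emph{(c)} have been solved,
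$I$ is singly generated.
\end{proposition}

\begin{proof}
The first claim is clear by commutativity. Let $X$ be a finite subset of the radical
of some stage. Multiplying the tensors from (a), we obtain $M\in\mathcal A\pt\mathcal A$
with $\pi(M)=1$, with $\|M\|$ as close to $1$ as we wish, and with $[x,M]$ as small as
we wish for $x\in X$. With $e$ from (b), the tensors $e.M.e/\|M\|\in\ball(I\pt I)$ show
that $I$ is $1$-amenable.

For $b\in I$ and $\delta>0$, consider the set of those $a\in I$ for which
$\|P(a)-b\|<\delta$ for some polynomial $P$ with $P(0)=0$. It is open, and it is dense
by (c). By Baire's theorem, some $a$ generates $I$.
\end{proof}

Starting the exhaustion at $R^\#$, we obtain:

\begin{corollary}\label{comm}
Every commutative, radical Banach algebra $R$ has a commutative, $1$-amenable, radical
extension.
\end{corollary}

The next lemma transports lower bounds for products to $\varepsilon$-extensions.

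\begin{lemma}\label{lower}
Let $B$ be an $\varepsilon$-extension of $A$. Let $a_0,b_0\in\ball A$, $0<\eta\le1$,
and $\psi_1,\dots,\psi_r\in\ball A^*$. Suppose that
$\frac1r\sum_l|\psi_l(a'b')|^2\ge\gamma$ for all $a',b'\in A$ with
$\|a'-a_0\|,\|b'-b_0\|<\eta$. Then $\|ab\|\ge\gamma/4-4\varepsilon$ for all $a,b\in B$
with $\|a-a_0\|,\|b-b_0\|<\eta$.
\end{lemma}

\begin{proof}
By (iii) and continuity, we may suppose that $a=a_0+\sum_{k\ge1}a_ky_k$, a finite sum
with $a_k\in A$, $\sum_{k\ge1}\|a_k\|<\eta$, and $(y_k,f_k)\in\Gamma$. For
$\omega\in\Omega$, put $a(\omega):=a_0+\sum_{k\ge1}a_kf_k(\omega)$, so that
$\|a(\omega)-a_0\|<\eta$. Treat $b$ in the same way. Multiplying out, we find
$c_k\in A$ with $\sum\|c_k\|\le4$, and $(p_k,g_k)\in\Gamma$, such that
\[
  ab=\sum_kc_kp_k\qquad\text{and}\qquad a(\omega)b(\omega)=\sum_kc_kg_k(\omega).
\]
Choose $(p_k',\bar g_k)\in\Gamma$. For $\psi\in\ball A^*$, let
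$h:=\sum_k\overline{\psi(c_k)}p_k'$, so that $\|h\|\le4$. Applying (i) to the pairs
$(p_kp_m',g_k\bar g_m)$, we obtain
\[
  \int_\Omega|\psi(a(\omega)b(\omega))|^2\,d\omega
  \le|\psi(E(abh))|+16\varepsilon\le4\|ab\|+16\varepsilon .
\]
Now average over $\psi=\psi_1,\dots,\psi_r$.
\end{proof}

\begin{theorem}\label{domain}
There is a non-zero, singly generated, $1$-amenable, radical Banach algebra which is
an integral domain.
\end{theorem}

\begin{proof}
Starting at $A_0=\comps$, solve the tasks (a), (b), and (c) by
$\varepsilon_n$-extensions $A_n=A_{n-1}\{z_n\}$, with maps $E_n\colon A_n\to A_{n-1}$.
By Proposition \ref{tower}, it is enough to choose the $\varepsilon_n$ such that the
resulting algebra $\mathcal A$ has no zero divisors. Note that $0\ne z_1\in I$.

The algebra $A_n$ embeds continuously into the integral domain
$\mathcal F_n:=\comps[[z_1,\dots,z_n]]$, with the topology of coefficientwise
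convergence. Let $\Lambda_n$ be the finite set of functionals
$\lambda\circ E_{m+1}\circ\dots\circ E_n$, where $m\le n$ and $\lambda$ is the
coefficient on $A_m$ of a monomial of degree at most $n$. By the form of the $E_j$,
each of them is a finite linear combination of coefficient functionals. Hence the set
\[
  K_n:=\Big\{a\in A_n:\|a\|\le2,\ \max_{\lambda\in\Lambda_n}|\lambda(a)|\ge1/n\Big\}
\]
has compact closure in $\mathcal F_n$, and this closure does not contain $0$. The
product of the closure with itself is again compact and does not contain $0$. So there
are $\gamma_n>0$ and $\psi_1,\dots,\psi_r\in\ball A_n^*$ with
$\frac1r\sum_l|\psi_l(a'b')|^2\ge\gamma_n$ for all $a',b'\in K_n$. The number
$\gamma_n$ is known before $\varepsilon_{n+1}$ is chosen. We can therefore arrange that
\[
  \sum_{j>n}\varepsilon_j\le\gamma_n/32\qquad(n\ge1).
\]

The $E_j$ induce contractive projections $\mathcal A\to A_m$, which converge pointwise to
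the identity. Their compositions with coefficient functionals thus separate the points of
$\mathcal A$. Let $a,b\in\mathcal A$ have norm one, and take such functionals with
$\lambda(a)\ne0$ and $\lambda'(b)\ne0$. Choose $\eta\in(0,1]$ such that $|\lambda|$ and
$|\lambda'|$ are bounded away from zero on the $2\eta$-balls about $a$ and $b$,
respectively.

For large $n$, there are $a_0,b_0\in\ball A_n$ with $\|a-a_0\|,\|b-b_0\|<\eta$, and the
$\eta$-balls of $A_n$ about $a_0$ and $b_0$ lie in $K_n$. Every $A_m$ with $m>n$ is a
$(\gamma_n/32)$-extension of $A_n$. Lemma \ref{lower} and approximation therefore give
$\|ab\|\ge\gamma_n/8>0$.
\end{proof}

\medskip
To obtain biprojectivity, we return to \eqref{key}. Let $G$ be the free abelian group
on generators $u_j$ $(j\in\nats)$. For an element of a group algebra over $G$, let
$\|\cdot\|_\infty$ be the supremum of the norms of its coefficients. The setting of the
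next lemma is as follows:
\begin{itemize}
\item $\mathcal A$ is a commutative, unital Banach algebra which contains $\comps[G]$,
with $G\subset\ball\mathcal A$;
\item $|\cdot|$ is a seminorm on $\mathcal A$ such that $|fy|\le|f|\,\|y\|$ for
$f,y\in\mathcal A$, and $|f|\le\|f\|_\infty$ for $f\in\comps[G]$;
\item $Z_n$, $w_\nu$, and $v_\nu$ are formed with $s_j:=u_j$, $t_j:=u_j^{-1}$, and
arbitrary $x_1,x_2,\ldots\in\ball\mathcal A$.
\end{itemize}

\begin{lemma}\label{moments}
Let $e_1,e_2,\ldots\in\ball\mathcal A$ be nilpotent. Then there is a non-decreasing
sequence of non-negative integers $m(n)\to\infty$ such that $|y|\le1$ for every finite
product $y$ of elements from the sets
\[
  \mathcal K_n:=\{ne_lw_\nu,\ ne_lv_\nu:\ \nu\text{ of level }n,\ 1\le l\le m(n)\}
  \qquad(n\ge1).
\]
\end{lemma}

\begin{proof}
Fix $r\ge1$. Constants implied by $O(\cdot)$ depend on $r$ only. For $p=1,\dots,r$, let
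$f_p:=\sum_j\zeta_p(j)u_j^{\sigma_p}$, where $\sigma_p=\pm1$ and $\zeta_p$ is one of the
vectors of Lemma \ref{vectors}. Let $f_p^{(j)}$ be $f_p$ with its $j$-th term removed.
Any product of at most $r$ of these forms has $\|\cdot\|_\infty=O(1)$. Indeed, its
coefficients are bounded by its $L^1$-norm on the dual group of $G$, which is $O(1)$ by
the inequalities of H\"older and Khintchine.

Suppose that $\zeta_1$ has level $n$. We claim that
\begin{equation}\label{wick}
  \Big\|f_1\cdots f_r-\sum_{p:\,\sigma_p=-\sigma_1}
  \langle\zeta_1,\zeta_p\rangle\prod_{p'\ne1,p}f_{p'}\Big\|_\infty=O(q^n).
\end{equation}
Let $J$ be the support of $\zeta_1$, and let $\mu:=|J|^{-1/2}\le q^n$. Then
$|\zeta_p(j)|\le\mu$ for all $p$ and all $j\in J$. The element in \eqref{wick} is the sum
over $j\in J$ of
\[
  \zeta_1(j)\Big(u_j^{\sigma_1}f_2\cdots f_r-\sum_{p:\,\sigma_p=-\sigma_1}
  \zeta_p(j)\prod_{p'\ne1,p}f_{p'}\Big).
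\]
Consider the coefficient at $g\in G$. It vanishes unless at most $r$ of the $u_j$ occur
in $g$, and each $j$ for which $u_j$ occurs contributes $O(\mu)$.

If $u_j$ does not occur in $g$, substitute $f_p=f_p^{(j)}+\zeta_p(j)u_j^{\sigma_p}$ in
$f_2\cdots f_r$ and expand. The term which never uses the second summand contributes
nothing. A term which uses it exactly once, at $p$, contributes only if
$\sigma_p=-\sigma_1$. It then agrees, up to $O(\mu^2)$, with the corresponding subtracted
term. All other terms are $O(\mu^2)$. Together with the factor $\zeta_1(j)$, such a $j$
contributes $O(\mu^3)$. Since $|J|\mu^3=\mu$, this proves \eqref{wick}.

Now let $L_1,\dots,L_r$ be among the $w_\nu$ and $v_\nu$, with $L_1$ of level $n$. Each
$L_p$ is a combination of two forms with the same sign $\sigma_p$ and the same level, with
coefficients in $\ball\mathcal A$. By multilinearity, \eqref{wick} remains true for the
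$L_p$ in the seminorm $|\cdot|$, with the inner products replaced by the sums
$\sum_jw_{\nu j}v_{\nu'j}$. These have norm at most $4q^n$ by \eqref{pair}, and the
remaining products have $|\cdot|=O(1)$. Hence there is a constant $C_r$ with
\[
  |L_1\cdots L_r|\le C_rq^n .
\]

Let $e_l^{N_l}=0$. Let $m(n)$ tend to infinity so slowly that $n^rC_rq^n\le1$ whenever
$1\le r\le N_1+\dots+N_{m(n)}$. If $y\ne0$ has $r$ factors, the highest level being $n$,
then $r\le N_1+\dots+N_{m(n)}$. Thus $|y|\le n^rC_rq^n\le1$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
Every separable, commutative, radical Banach algebra $R$ has a singly generated,
$1$-amenable, biprojective, radical extension $B$. The bimodule map
$\rho\colon B\to B\pt B$ can be chosen contractive.
\end{theorem}

\begin{proof}
Starting at $A_0:=\ell^1(G,R^\#)$, solve the tasks (b) and (c). After each step, factor
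out the closed ideal generated by $z^N$, with $N$ as in Lemma \ref{renorm}. Since $E$
vanishes on this ideal, the quotient is still an extension with a contractive module
projection onto the preceding stage. The element $e$ in (b) is now nilpotent.

We obtain a separable algebra $\mathcal A$, a contractive, $A_0$-linear projection
$E\colon\mathcal A\to A_0$, and, by Proposition \ref{tower}, a singly generated, radical
ideal $I\supset R$. By (b), $I$ has an approximate identity $(e_l)_{l\ge1}$ of nilpotent
elements of norm at most one. Define
\[
  |f|:=\sup\{\|E(fy)\|_\infty:y\in\ball\mathcal A\}\qquad(f\in\mathcal A),
\]
and let $x_1,x_2,\dots$ be dense in $\ball\mathcal A$. We are in the setting of
Lemma \ref{moments}, and $|a|=\|a\|$ for $a\in R$.

Let $\|\cdot\|'$ be the Minkowski functional of the convex hull of the semigroup generated
by $\ball\mathcal A$ and all the $\mathcal K_n$. It is a submultiplicative seminorm, and
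Lemma \ref{moments} shows that $|\cdot|\le\|\cdot\|'\le\|\cdot\|$. Let $D$ be the Hausdorff
completion of $(\mathcal A,\|\cdot\|')$, and let $B$ be the closure of the image of $I$. Then
$B$ is a singly generated, radical ideal of $D$. It contains $R$ isometrically and has the
approximate identity $(e_l)$.

If $m(n)\ge l$ and $0\le k\le n$, then \eqref{key} gives, in $B\pt B$,
\[
  \|e_l.(x_k.Z_n-Z_{n'}.x_k).e_l\|\le n^{-2}+4q^n .
\]
The case $k=0$ shows that $M_l:=\lim_ne_l.Z_n.e_l$ exists. The cases $k\ge1$ show that
$[x_k,M_l]=0$, so that $[x,M_l]=0$ for all $x\in D$. Since $\|M_l\|\le1$ and
$\pi(M_l)=e_l^2$, the algebra $B$ is $1$-amenable.

Finally, $e_h^2.M_l=e_h.M_l.e_h=e_l.M_h.e_l=e_l^2.M_h$, and therefore
\[
  b.M_l-b.M_h=(b-be_h^2).M_l-(b-be_l^2).M_h\qquad(b\in B).
\]
Hence $\rho(b):=\lim_lb.M_l=\lim_lM_l.b$ exists. It is a contractive bimodule map with
$\pi(\rho(b))=b$.
\end{proof}

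With a smaller unit ball, the same construction makes multiplication compact.

\begin{theorem}\label{compact}
There is a non-zero, commutative, amenable, radical Banach algebra with compact
multiplication.
\end{theorem}

\begin{proof}
Let $R$ be the norm closure of the algebra of Volterra convolution operators on
$L^2[0,1]$ with kernels in $L^1[0,1]$, and let $A:=R^\#$. Then $R$ is a commutative,
radical algebra of compact operators. The kernels $t^{-1}\chi_{[t,2t]}$ give, as $t\to0$,
an approximate identity of nilpotent contractions, which converge strongly to $1$ together
with their adjoints. By Cohen's factorization theorem, each element of $R$ is a product of
any prescribed number of elements of $R$. Since $y\mapsto ayb$ is compact for compact
operators $a$ and $b$, the algebra $R$ has compact multiplication.

Inductively, choose a sequence $(e_l)$ from this approximate identity, with $t\to0$, and
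finite rank orthogonal projections $0=P_0\le P_1\le\cdots$, such that
\[
  \|e_l-P_le_lP_l\|,\ \ \|(1-e_l)P_{l-1}\|,\ \ \|P_{l-1}(1-e_l)\|,\ \
  \|e_ke_l-e_k\|\ \le\ 4^{-l}\qquad(k<l).
\]
For $l\ge2$, let
\[
  d_l:=e_{l+1}-e_l,\qquad d_l':=e_{l+2}-e_{l-1},\qquad Q_l:=P_{l+2}-P_{l-2}.
\]
If $d\in\{d_l,d_l'\}$, then $d$ is within $O(4^{-l})$ of both $Q_ld$ and $dQ_l$. So, for
$a\in\ball A$, the operator $da=ad$ is within $O(4^{-l})$ of $Q_l\,da\,Q_l$. As $Q_lQ_h=0$
for $|l-h|\ge4$, there is $C$ such that, for all finite sums,
\begin{equation}\label{czero}
  \Big\|\sum_ld_la_l\Big\|,\ \Big\|\sum_ld_l'a_l\Big\|\le C\qquad(a_l\in\ball A).
\end{equation}
Also, $\|d_ld_l'-d_l\|=O(4^{-l})$. Hence $\sum_{l=2}^Ld_ld_l'=e_{L+1}-c_L$, where $c_L$
converges to some $c\in R$.

Apply Lemma \ref{moments} to $\mathcal A=\ell^1(G,A)$ and $|\cdot|=\|\cdot\|_\infty$, with
$x_1,x_2,\dots$ running through all $u_j^{\pm1}$ and a dense subset of $\ball A$. Choose
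$n_2<n_3<\cdots$ with $n_l\ge4^l$ and $m(n_l)\ge l+2$. Then choose $\kappa_n\to\infty$ with
$2\le\kappa_n\le2n^{1/4}$ and $\kappa_{n_l}\le2^l$. Let $\mathcal X$ be the set of all sums
\[
  \sum_{l=2}^L\pm d_lu_{j_l}^{-1}\qquad\text{and}\qquad\sum_{l=2}^L\pm d_l'u_{j_l}
  \qquad(L\ge2,\ j_l\in J_{n_l}).
\]
By \eqref{czero}, $|Xf|\le C|f|$ for $X\in\mathcal X$ and $f\in\mathcal A$.

We call the members of $\mathcal K_n\cup\{u_j^{\pm1}:j\in J_n\}$ letters of weight
$\kappa_n$, and the members of $C^{-1}\mathcal X$ letters of weight $2$. For a word $\sigma$
in these letters, let $\kappa(\sigma)$ be the product of the weights. Note that
$|\sigma|\le1$. Let $e_l^{N_l}=0$ and $\tau_l:=2^{-l}/N_l$. For a word
$f=e_{l_1}\cdots e_{l_r}$, put $\tau(f):=\tau_{l_1}+\dots+\tau_{l_r}$. Then $f=0$ in $R$
unless $\tau(f)\le1$. Empty words are allowed in both cases.

Let $\|\cdot\|'$ be the Minkowski functional, on $A[G]$, of the convex hull of the elements
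\begin{equation}\label{gens}
  \kappa(\sigma)^{\tau(f)-1}\,af\sigma\qquad(a\in\ball A).
\end{equation}
A product of two of these is a third one, multiplied by a scalar in $(0,1]$. So
$\|\cdot\|'$ is an algebra norm. It dominates $|\cdot|$, and
$\|a\sigma\|'\le\|a\|\kappa(\sigma)$. Let $D$ be the completion, and let $B$ be the closure
of $R[G]$ in $D$. Then $B$ is a non-zero, radical ideal with the approximate identity $(e_l)$.

We show that $B$ has compact multiplication. For fixed $k$, the $l$-th summand of any
element of $e_k\mathcal X$ has norm $O(4^{-l}2^l)$ in $D$, and it can take only finitely many
values. So $e_k\mathcal X$ is relatively compact. Since $\mathcal X$ is bounded in $D$, the
same is true of $b\mathcal X$ for every $b\in R$.

Fix $b\in R$, $l\ge1$, and $h\in\nats$. If $\kappa(\sigma)>2^h$, the product of $e_lb$ with
\eqref{gens} has norm at most $\|b\|2^{-h\tau_l}$. The remaining elements \eqref{gens} have
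the form $a\sigma$, where $a\in\ball A$ and $\sigma$ has at most $h$ letters, each taken from
a fixed finite set or from $C^{-1}\mathcal X$. Writing $e_lb=b_0b_1\cdots b_h$ in $R$, we see
that their products with $e_lb$ form a relatively compact set. Letting $h\to\infty$, we find
that multiplication by $e_lb$ is compact on $D$. The elements with this property form a
closed ideal, which therefore contains $B$.

It remains to prove amenability. For $n\ge n_l$, \eqref{key} gives, in $B\pt B$,
\[
  \|d_l.(x_k.Z_n-Z_{n'}.x_k).d_l'\|\le
  4\kappa_n^2n^{-2}+16q^n\max(\kappa_n,\kappa_{n+1})^2\max(1,\|x_k\|')^2 .
\]
For each fixed $k$, this is $O(n^{-3/2})$, uniformly in $l$. As before,
$T_l:=\lim_nd_l.Z_n.d_l'$ exists, commutes with $D$, and satisfies $\pi(T_l)=d_ld_l'$.
Moreover, $\|T_l-d_l.Z_{n_l}.d_l'\|=O(2^{-l})$. Averaging over signs $\epsilon_l$ and indices
$j_l\in J_{n_l}$, we have
\[
  \sum_{l=2}^Ld_l.Z_{n_l}.d_l'={\mathbb E}\,
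  \Big(\sum_{l=2}^L\epsilon_ld_lu_{j_l}^{-1}\Big)\otimes
  \Big(\sum_{l=2}^L\epsilon_ld_l'u_{j_l}\Big),
\]
and the right side has norm at most $4C^2$. So the tensors
$M_L:=(1-c)^{-1}.\sum_{l=2}^LT_l$ are bounded and commute with $B$, and
$\pi(M_L)b=(1-c)^{-1}(e_{L+1}-c_L)b\to b$ for all $b\in B$.
\end{proof}

\medskip
If commutativity is given up, the nilpotent factors $e_l$ are no longer needed, and $(Z_n)$
itself can be made to converge. The example in \cite{Run1} rests on finding a badly behaved
corner inside an amenable algebra. It turns out that every separable, unital Banach algebra
is a corner, even of a contractible algebra. The relations we use are those of J.\ Cuntz
(\cite{Cun}).

\begin{theorem}\label{contr}
Let $A$ be a separable, unital Banach algebra. Then there are an infinite-dimensional,
contractible Banach algebra $D$, with a diagonal of norm one, and an idempotent $p\in D$,
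such that $pDp$ is isometrically isomorphic to $A$.
\end{theorem}

\begin{proof}
On the vector space spanned by the finite words over $\nats$, let $s_j$ prefix the letter
$j$. Let $t_j$ delete an initial $j$ and annihilate all other words, and let $p$ project onto
the empty word. Then
\[
  t_js_l=\delta_{jl}1,\qquad p^2=p,\qquad t_jp=ps_j=0 .
\]
The non-zero elements of the monoid generated by these operators are the $s_\alpha t_\beta$
and $s_\alpha pt_\beta$, where $s_\alpha$ and $t_\beta$ are possibly empty products of the
$s_j$ and the $t_j$. Let $\mathcal C$ be the algebra of formal finite sums
\[
  \sum\lambda_{\alpha\beta}\,s_\alpha t_\beta+\sum a_{\alpha\beta}\,s_\alpha pt_\beta
  \qquad(\lambda_{\alpha\beta}\in\comps,\ a_{\alpha\beta}\in A),
\]
where the coefficients commute with the monoid. Let $\|\cdot\|_1$ be the sum of the norms of
the coefficients, and define $\varphi\colon\mathcal C\to A$ by $pcp=\varphi(c)p$. Let
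$x_1,x_2,\dots$ run through all $s_j$ and $t_j$ and a dense subset of $(\ball A)p$. Put
\[
  \mathcal W_n:=\{t_j,\,4^nw_\nu\},\qquad\mathcal V_n:=\{s_j,\,4^nv_\nu\}
  \qquad(j\in J_n,\ \nu\text{ of level }n),
\]
and let $\mathcal W$ and $\mathcal V$ be their unions over $n$. For $w\in\mathcal W$ and
$v\in\mathcal V$, we have $wp=pv=0$, and $\|wv\|_1\le1$ by \eqref{pair}.

We claim that $\|\varphi(\sigma)\|\le1$ for every word $\sigma$ in
$\mathcal W\cup\mathcal V\cup(\ball A)p$. We use induction, first on the number of letters of
the form $4^nw_\nu$ or $4^nv_\nu$, and then on the length.

Suppose that no letter from $\mathcal W$ is immediately followed by one from $\mathcal V$. If
$\sigma$ has a letter from $\mathcal W$, the last such letter is followed, in $p\sigma p$, by
a multiple of $p$, so that $p\sigma p=0$. If not, the same argument applies to the first
letter from $\mathcal V$. If there are no letters of either kind, the claim is trivial.

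Otherwise, $\sigma$ has a subword $wv$. If this is $t_js_l$, then $\sigma$ is zero or equals a
shorter word. In all other cases, we use $\|wv\|_1\le1$ to write $wv$ as an absolutely convex
combination of words in the $s_j$, the $t_j$, and $(\ball A)p$. This lowers the first induction
parameter, and the claim follows.

Let $D$ be the Hausdorff completion of $\mathcal C$ with respect to the Minkowski functional of
the absolutely convex hull of all these words, including the empty one. By the claim,
$\varphi$ extends to a contraction $D\to A$. Hence $a\mapsto ap$ is an isometry from $A$ onto
$pDp$. In particular, $1\ne0$ in $D$, so that the $s_j$ are linearly independent.

We prove contractibility in a slightly more general form:
\begin{itemize}
\item[$(*)$] Let $Q$ be a Banach algebra containing a homomorphic image of $\mathcal C$ as a
dense subalgebra. Suppose that $a\mapsto ap$ is continuous from $A$ to $Q$, and that
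$\|g\|_Q=O(2^n)$ for $g\in\mathcal V_n\cup\mathcal W_n$. Then $(Z_n)$ converges in $Q\pt Q$ to
a diagonal.
\end{itemize}
Indeed, $\|w_\nu\|_Q$ and $\|v_\nu\|_Q$ are $O(2^{-n})$ at level $n$. For fixed $k$, the right
side of \eqref{key} is therefore $O(4^{-n}+4^nq^n)$. So $Z:=\lim_nZ_n$ exists and commutes
with all $x_k$, which generate a dense subalgebra. Also, $\pi(Z)=\lim_n\pi(Z_n)=1$.

This applies to $Q=D$, where $\|Z_n\|\le1$.
\end{proof}

\begin{corollary}\label{refl}
There is an infinite-dimensional, contractible Banach algebra whose underlying Banach space is
a quotient of $\ell^r$ for some $r\in(1,2)$. In particular, it is amenable and reflexive.
\end{corollary}

\begin{proof}
Take $A=\comps$ in the preceding proof. Let $\mathcal G_n:=\mathcal V_n\cup\mathcal W_n$, with
$p$ added to $\mathcal G_1$. By the proof of Lemma \ref{vectors}, $|\mathcal G_n|$ grows at most
exponentially. So there is $r'\in(2,\infty)$ with $\sum_n|\mathcal G_n|2^{-nr'}\le1$. Let $r$ be
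the conjugate exponent.

For a function $f$ on the free monoid over the disjoint union of the $\mathcal G_n$, let $f_k$
be its restriction to the words of length $k$. Let $\mathcal L$ be the space of those $f$ for which
\[
  \|f\|:=\Big(\sum_{k\ge0}(1+k)^r\|f_k\|_r^r\Big)^{1/r}<\infty .
\]
It is isometric to $\ell^r$. By H\"older's inequality, $\sum_k\|f_k\|_r\le c\|f\|$ for a constant
$c$. We have $\|(f*g)_k\|_r\le\sum_j\|f_j\|_r\|g_{k-j}\|_r$ and $1+k\le(1+j)+(1+k-j)$. Young's
inequality thus gives $\|f*g\|\le2c\|f\|\|g\|$, and $\mathcal L$ is a Banach algebra after the
norm has been rescaled.

Send the letter $g\in\mathcal G_n$ to $2^{-n}g\in D$. By H\"older's inequality and the choice of
$r'$, the image of $f_k$ has norm at most $\|f_k\|_r$. We thus get a bounded homomorphism
$\mathcal L\to D$. Its range $Q$, with the quotient norm, is infinite-dimensional and satisfies
the hypotheses of $(*)$.
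\end{proof}

The algebras of Theorems \ref{domain}, \ref{main}, and \ref{compact} come from three different
constructions, and I have not been able to combine all their properties. The proof of
Theorem \ref{domain} uses contractive projections onto the stages, and the renorming in
Theorem \ref{main} gives no control over such projections. We are left with the following:

\begin{question}
Is there a non-zero, biprojective, amenable, radical Banach algebra which is an integral domain?
\end{question}

\end{document}
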